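\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage[a4paper,width={16cm},left=2.5cm,bottom=3cm,top=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title{Optimal regularity estimates for stationary measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study measures on a closed manifold of dimension $d\ge3$ which are stationary for the $n$-th Laplace eigenvalue, with no compactness assumption on the Sobolev embedding. We determine the optimal codimension of their singular set and the optimal integrability of their density in terms of a ratio of eigenvalues, and we bound the density with the optimal dependence on $n$. For $3\le d\le6$ this gives a converse of the Cwikel--Lieb--Rozenblum inequality for harmonic maps into spheres. As an application, the maximizers of the $n$-th eigenvalue equidistribute as $n\to\infty$, and for $3\le d\le 6$ their densities are bounded independently of $n$.
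\end{abstract}

\maketitle

\section{Introduction}

Throughout the paper $(M,g)$ is a smooth, closed, connected Riemannian manifold of dimension $d\ge2$. Integrals are taken with respect to its volume measure $\Vol$ unless another measure is displayed. The variational eigenvalues of a Radon measure $\mu$ on $M$ are
\[
\la_n(\mu):=\inf_{F}\sup_{v\in F\setminus\{0\}}\frac{\int_M|\nabla v|^2}{\int_M v^2\,d\mu},
\qquad \la_\infty(\mu):=\lim_{n\to\infty}\la_n(\mu),
\]
where $F$ runs over the $(n+1)$-dimensional subspaces of $C^\infty(M)$ that inject into $L^2(\mu)$.

\begin{definition}\label{def_sta}
A probability measure $\mu$ with $\la_n(\mu)<\infty$ is \emph{stationary} for $n\ge1$ if
\begin{equation}\label{eq_sta}
\limsup_{\e\to0^+}\frac1\e\bigl[\la_n(\mu+\e(\nu-\mu))-\la_n(\mu)\bigr]\le0
\end{equation}
for every probability measure $\nu=h\Vol$ with $h\in L^\infty(M)$.
\end{definition}

This notion is due to Ambrosio and Siclari \cite{AS}. They assume that
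\begin{equation}\label{hp_compact}
H^1(M)\hookrightarrow L^2(\mu)\quad\text{is compact},
\end{equation}
and they require \eqref{eq_sta} for all $\nu$ with the same property, so Definition \ref{def_sta} asks for less. The main examples of stationary measures are the solutions of
\begin{equation}\label{prob_max}
\Lambda_n:=\sup\{\la_n(\mu):\ \mu\text{ is a probability measure without atoms}\}.
\end{equation}
Our aim is to determine how regular a stationary measure must be, and how its regularity deteriorates as $n$ grows.

\subsection{Connections with harmonic maps}
The regularity of extremal measures on surfaces was first studied by Kokarev \cite{K}. Under \eqref{hp_compact}, Karpukhin and Stern \cite{KS1,KS2} showed that maximizers are energy densities of smooth harmonic maps into spheres when $n=1$ and $d\le5$, or $n=d=2$. The main theorem of \cite{AS} covers all $n$ and $d$: a stationary measure satisfying \eqref{hp_compact} is the normalized energy density of a weakly harmonic map into a sphere. For $d\ge3$ that theorem only places the density in $L^1$.

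The strongest results known to us are due to Vinokurov \cite{V1,V2}. He proved that \eqref{prob_max} has a solution whenever $d\ge3$. He also proved that every local maximizer without atoms and with $\la_n>0$ is induced by a harmonic map into a finite-dimensional sphere. The singular set of this map has dimension at most $d-7$, and it is empty if \eqref{hp_compact} holds; see \cite[Theorem 1.1, Remark 1.2]{V2}.

These regularity results are qualitative, and they leave open what happens between the general case and \eqref{hp_compact}. To our knowledge, the only estimate with a controlled dependence on $n$ is the bound $\la_n(\mu)\le Cn^{2/d}$ of Grigor'yan, Netrusov and Yau \cite{GNY}, which is an $L^1$ bound for the energy density.

\subsection{Main results}
We begin by identifying the stationary measures. The \emph{spectral index} of a weakly harmonic map $\Phi$ into a sphere is the index of the quadratic form $v\mapsto\int_M|\nabla v|^2-|\nabla\Phi|^2v^2$ on $C^\infty(M)$.

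\begin{proposition}\label{prop_char}
Let $d\ge2$ and $n\ge1$.
\begin{enumerate}[(i)]
\item Let $\mu$ be stationary for $n$, and assume that
\begin{equation}\label{hp}
\mu\text{ has no atoms and }\la_n(\mu)>0.
\end{equation}
Then $\la_n(\mu)$ is an eigenvalue of finite multiplicity, and
\begin{equation}\label{eq_rep}
\la_n(\mu)\,\mu=|\nabla\Phi|^2\Vol
\end{equation}
for a weakly harmonic map $\Phi:M\to\Sp^{m-1}$, $2\le m<\infty$, of spectral index $n$.
\item Conversely, let $\Phi:M\to\Sp^{m-1}$ be weakly harmonic of spectral index $n$. Then its normalized energy measure $\mu$ satisfies \eqref{eq_rep}, and \eqref{eq_sta} holds for every probability measure $\nu$ for which $H^1(M)\to L^2(\nu)$ is bounded.
\end{enumerate}
\end{proposition}

For local maximizers, \eqref{eq_rep} is Vinokurov's theorem, and our proof of (i) uses several of his ideas. Condition \eqref{hp} follows from \eqref{hp_compact}, and neither half of it can be dropped (Remark \ref{rem_hp}).

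Our main result is stated in terms of the increasing sequence
\[
\tau_k:=\frac{(k-2)^2}{4(k-1)},\qquad k\ge3 .
\]

\begin{theorem}\label{theor_main}
Let $d\ge3$ and $\tau\ge1$, and let $k$ be the least integer with $\tau_k\ge\tau$. There is a constant $C$, depending only on $(M,g)$ and $\tau$, with the following property. Let $\mu$ be stationary for $n$ and satisfy \eqref{hp}, and let $N\ge n$ be such that
\[
\la_N(\mu)\ge\tau\,\la_n(\mu).
\]
Write $\la=\la_n(\mu)$ and $\mu=f\Vol$, and let $\Sigma$ be the singular set of the map $\Phi$ in \eqref{eq_rep}.
\begin{enumerate}[(i)]
\item If $k>d$, then $\Phi$ and $f$ are smooth, and
\[
\int_M(\la f)^{d/2}\le CN,\qquad \max_M\la f\le e^{CN}.
\]
\item If $k\le d$, then for every $\rho>0$
\begin{equation}\label{eq_main}
\Vol\bigl(\{\dist(\cdot,\Sigma)<\rho\}\cup\{\la f>\rho^{-2}\}\bigr)\le C\rho^kN^{k/d}.
\end{equation}
In particular $\mathcal H^{d-k}(\Sigma)\le CN^{k/d}$ and $\norm{\la f}_{L^{k/2,\infty}}\le CN^{2/d}$.
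\end{enumerate}
\end{theorem}

Section \ref{sec_ex} shows that, for every $\tau$, the codimension $k$, the exponent $k/2$ and the powers of $N$ in the integral bounds for $f$ are optimal. It also shows that exponential growth of the maximum does occur.

One can always take $\tau=1$ and $N=n$. Then $k=7$, since $\tau_6<1<\tau_7$. This gives the first two parts of the next statement. The third replaces \eqref{hp_compact} by a sharp condition.

\begin{corollary}\label{cor}
Let $d\ge3$, let $\mu$ be stationary for $n$ and satisfy \eqref{hp}. With the notation above and $C=C(M,g)$, the following hold.
\begin{enumerate}[(i)]
\item If $d\le6$, then $C^{-1}n-1\le\int_M|\nabla\Phi|^d\le Cn$.
\item If $d\ge7$, then $\mathcal H^{d-7}(\Sigma)\le Cn^{7/d}$ and $\norm{\la f}_{L^{7/2,\infty}}\le Cn^{2/d}$.
\item The map $\Phi$ is smooth if and only if \eqref{hp_compact} holds, if and only if
\[
\la_\infty(\mu)>\frac{(d-2)^2}{4(d-1)}\,\la_n(\mu).
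\]
\end{enumerate}
\end{corollary}

The lower bound in (i) is the Cwikel--Lieb--Rozenblum inequality. Hence, for $3\le d\le 6$, the spectral index of a harmonic map is comparable to its $d$-energy, whatever the dimension of the target sphere.

For maximizers the estimates become independent of $n$.

\begin{theorem}\label{theor_max}
Let $d\ge3$ and, for each $n\ge1$, let $\mu_n=f_n\Vol$ be a solution of \eqref{prob_max}. There is $C=C(M,g)$ such that:
\begin{enumerate}[(i)]
\item $f_n\le C$ on $M$ if $d\le6$, and $\norm{f_n}_{L^{7/2,\infty}}\le C$ if $d\ge7$;
\item $\mu_n(B_r(x))\le Cr^d$ for all $x\in M$ and $r\ge n^{-1/d}$;
\item as $n\to\infty$, $\mu_n\rightharpoonup\Vol/\Vol(M)$ and $n^{-2/d}\Lambda_n\to\kappa_d\Vol(M)^{1-2/d}$, where $\kappa_d\in(0,\infty)$ depends only on $d$.
\end{enumerate}
\end{theorem}

The range $3\le d\le6$ for the uniform bound is exact. On $\Sp^2$ the maximizers of $\la_1$ concentrate under the M\"obius group. On $\Sp^d$ with $d\ge7$, $\la_2$ is maximized by an unbounded density \cite{V1}.

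To prove Theorem \ref{theor_main} we apply the decomposition into annuli of \cite{GNY} to the quantity we want to bound, such as $|\nabla\Phi|^d\Vol$, in place of $\mu$. One of the annuli is then small and stable. The main point is an estimate on stable annuli that does not depend on the ratio of their radii.

On stable balls we use the method of Naber and Valtorta \cite{NV}. Their results can be applied to each single map, but their constants depend on the target, whose dimension we do not control. We therefore carry out the argument for maps into the Hilbert sphere. For minimal hypersurfaces of bounded area, the size of the singular set was bounded in terms of the index by Song \cite{So} and by Aiex, McCurdy and Minter \cite{AMM}. Here no bound on the energy is assumed.

Section \ref{sec_func} contains the basic facts on locally stable maps and the proof of Proposition \ref{prop_char}. Theorems \ref{theor_main} and \ref{theor_max} are proved in Sections \ref{sec_reg} and \ref{sec_max}, and Section \ref{sec_ex} gives the examples.

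\section{Functional setting, locally stable maps and outer variations}\label{sec_func}

\subsection{Functional setting}
For a measure or an integrable function $\sigma$ we set
\[
Q_\sigma(v):=\int_M|\nabla v|^2-\int_Mv^2\,d\sigma .
\]
For $U$ open, $\ind(\sigma;U)$ is the supremum of the dimensions of the subspaces of $C_c^\infty(U)$ on which $Q_\sigma$ is negative definite, and $\ind(\sigma):=\ind(\sigma;M)$. The index is superadditive on disjoint open sets, and for $t>0$
\begin{equation}\label{eq_ind}
\la_N(\mu)\ge t\iff\ind(t\mu)\le N .
\end{equation}
For $K$ a point, the next statement can be found in \cite[Section 2]{V1}.

\begin{proposition}\label{prop_nbhd}
Let $\sigma\ge0$ be a finite measure without atoms and with $\ind(\sigma)<\infty$. Every compact set $K$ with $\mathcal H^{d-2}(K)<\infty$ and $\sigma(K)=0$ has a neighbourhood $U$ with $\ind(\sigma;U)=0$. Moreover, restriction extends to a bounded map $H^1(M)\to L^2(\sigma)$.
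\end{proposition}

\begin{proof}
The set $K$ has zero capacity. So there are smooth $0\le\zeta_i\le1$, equal to $1$ near $K$, with supports shrinking to $K$ and $\zeta_i\to0$ in $H^1$. If $v$ is smooth and $Q_\sigma(v)<0$, then $Q_\sigma((1-\zeta_i)v)<0$ for large $i$. If $U$ did not exist, we would thus find infinitely many functions with disjoint supports on which $Q_\sigma<0$, a contradiction.

In particular every point has such a neighbourhood. A subordinate partition of unity with $\sum\eta_i^2=1$ gives $\int v^2d\sigma\le\sum\int|\nabla(\eta_iv)|^2\le C\norm v^2_{H^1}$.
\end{proof}

Suppose that $\sigma\neq0$ and that this trace map is bounded. By the Poincar\'e inequality, $\int|\nabla v|^2+\int v^2d\sigma$ is equivalent to $\norm v_{H^1}^2$. The trace extends to $H^1(M;\ell^2)$ and commutes with every Lipschitz map $G:\ell^2\to\ell^2$. Indeed, if smooth maps $u_i$ converge to $u$ in $H^1$, then $G(u_i)\rightharpoonup G(u)$ in $H^1$, while $G(u_i)$ converges in $L^2(\sigma)$ to $G$ of the trace of $u$.

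\subsection{Locally stable harmonic maps}
Following \cite{V1}, we work with the unit sphere $\Sp$ of $\ell^2$. Results similar to those of this subsection appear in \cite[Section 5]{V1}. We give proofs because we need constants that do not depend on the map.

A \emph{harmonic map} on $M$, or on an open subset of $\R^d$, is a map $\Phi\in H^1_{\rm loc}$ with values in $\Sp$ that solves weakly
\[
-\Delta\Phi=V\Phi,\qquad V:=|\nabla\Phi|^2 .
\]
An open set $U$ is \emph{$\tau$-stable} if $\ind(\tau V;U)=0$, and \emph{stable} if it is $1$-stable. The map is \emph{locally stable} if every point has a stable neighbourhood. We assume this from now on. Constants $C,c$ do not depend on $\Phi$.

If $\Psi$ is another $H^1$ map into $\Sp$ and $w=\Phi-\Psi$, then $2\Phi\cdot w=|w|^2$. Let $U$ be stable and $\eta\in C_c^\infty(U)$. Testing the equation with $\eta^2w$ gives
$\int\nabla\Phi\cdot\nabla(\eta^2w)=\frac12\int V\eta^2|w|^2\le\frac12\int|\nabla(\eta w)|^2$. Hence
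\begin{equation}\label{eq_cacc}
\frac12\int|\nabla(\eta w)|^2\le\int|\nabla\eta|^2|w|^2-\int\nabla\Psi\cdot\nabla(\eta^2w).
\end{equation}
Similarly, if $w$ has compact support in $U$, then $\int_U|\nabla\Psi|^2-|\nabla\Phi|^2=Q_V(w)\ge0$. So $\Phi$ minimizes the energy locally, and its stress-energy tensor is divergence free.

Let $X=X_x:=\frac12\nabla\dist(x,\cdot)^2$ and $I(r):=\int_{B_r(x)}(1-|X|^2/r^2)V$. We test the stress-energy tensor with $(1-|X|^2/r^2)_+X$. Since $\nabla X=\mathrm{Id}+O(r^2)$ on $B_r(x)$, we get
\begin{equation}\label{eq_poh}
rI'(r)=\frac2{r^2}\int_{B_r(x)}|X|^2V=(d-2+O(r^2))I(r)+\frac4{r^2}\int_{B_r(x)}|\partial_X\Phi|^2 .
\end{equation}
Fix a small $r_0=r_0(M,g)\le1$, such that in particular normal coordinates on balls of radius $r_0$ are $2$-bi-Lipschitz, and set $r_1:=r_0/10$. For $r\le r_0$ the density $\Theta(x,r):=e^rr^{2-d}I(r)$ satisfies
\begin{equation}\label{eq_mono}
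\partial_r\Theta(x,r)\ge\frac12\Theta(x,r)+4r^{-1-d}\int_{B_r(x)}|\partial_X\Phi|^2 .
\end{equation}
In $\R^d$ we omit the factor $e^r$, and $\partial_r\Theta$ equals the last term. If $d\ge3$, then \eqref{eq_poh} gives $I(r)\le4r^{-2}\int_{B_r}|X|^2V$. Absorbing the part of this integral over $B_{r/4}$, we obtain
\begin{equation}\label{eq_shell}
\Theta(x,r)\le Cr^{2-d}\int_{B_r(x)\setminus B_{r/4}(x)}V\qquad(d\ge3).
\end{equation}

\begin{proposition}\label{prop_eps}
There is $\e_0>0$ such that, if $r\le r_0$ and $\Theta(x,r)<\e_0$, then $\Phi$ is smooth on $B_{r/4}(x)$ and $|\nabla\Phi|\le16/r$ there.
\end{proposition}

\begin{proof}
By monotonicity, $e(y,s):=s^{2-d}\int_{B_s(y)}V\le C\e_0$ for $y\in B_{r/2}(x)$ and $s\le r/8$. Suppose that $s$ is so small that $B_s(y)$ is stable, and rescale so that $s=1$. Write $e=e(y,1)$, and let $v$ be the $\ell^2$-valued harmonic function on $B_1(y)$ with the boundary values of $\Phi$.

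Since $|\Delta\Phi|=V$, the Green representation gives $\norm{\Phi-v}_{L^1}\le Ce$. Also $\norm{\nabla(\Phi-v)}_{L^2}^2\le e$. Nash's inequality for $|\Phi-v|$ yields $\norm{\Phi-v}^2_{L^2}\le Ce^{1+2/(d+2)}$. We apply \eqref{eq_cacc} with $\Psi$ a point of $\Sp$ nearest to $v(y)$. For $\theta\le1/4$ we find
\[
e(y,\theta)\le C\theta^{-d}\int_{B_{2\theta}(y)}|\Phi-v(y)|^2\le C\bigl(\theta^2+\theta^{-d}e^{2/(d+2)}\bigr)e .
\]
This is at most $\theta^{3/2}e$ if first $\theta$ and then $\e_0$ are small. By iteration, $\int_{B_s(y)}V\le C_\Phi s^{d-1/2}$ for $y\in B_{r/2}(x)$ and small $s$. The gradient of the Green function is $O(\dist^{1-d})$, so $\nabla\Phi$ is locally bounded in $B_{r/2}(x)$. Elliptic estimates for $\Phi\cdot a$, which are uniform in $a\in\Sp$, now show by bootstrapping that $\Phi$ is smooth in $B_{r/2}(x)$.

The uniform bound follows by Schoen's argument \cite{S}. Bochner's formula gives $\Delta V\ge-CV-2V^2$. Let $y$ maximize $(3r/8-\dist(x,y))^2V(y)$ on $B_{3r/8}(x)$. If the maximum exceeds $4$, then $s:=V(y)^{-1/2}<r/4$ and $V\le4s^{-2}$ on $B_s(y)$. The mean value inequality gives $1\le Ce(y,s/2)\le C\e_0$, which is false for small $\e_0$. So the maximum is at most $4$, and the bound follows.
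\end{proof}

We set
\[
S_\rho:=\{x:\Theta(x,\rho)\ge\e_0\},\qquad 0<\rho\le r_0 .
\]
The singular set of $\Phi$ is then $\Sigma=\bigcap_\rho S_\rho$. Since $V\in L^1$, the usual covering argument gives $\mathcal H^{d-2}(\Sigma)=0$.

\subsection{Outer variations}
Let $\mu$ satisfy \eqref{hp}, and write $\la=\la_n(\mu)$ and $Q=Q_{\la\mu}$. By \eqref{eq_ind} and Proposition \ref{prop_nbhd}, $Q$ is a bounded form on $H^1(M)$. The spectral theorem gives a $Q$-orthogonal splitting $H^1(M)=E_-\oplus Z$ into closed subspaces, where $Q$ is negative definite on $E_-$, $Q\ge0$ on $Z$, and $\dim E_-=\ind(\la\mu)\le n$. The kernel $E\subset Z$ of $Q$ is the eigenspace of $\la$. On $E$ the norms of $H^1$ and $L^2(\mu)$ are equivalent.

The key inequality of \cite{AS} remains true without \eqref{hp_compact}.

\begin{proposition}\label{prop_var}
Let $\mu$ be stationary for $n$, and let $Z'\subset Z$ be a closed subspace of codimension at most $n$ in $H^1(M)$. For every bounded probability density $h$ there is $\varphi\in E\cap Z'$ with
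$\int\varphi^2d\mu\le1\le\int\varphi^2h$.
\end{proposition}

\begin{proof}
Let $\mu_\e=(1-\e)\mu+\e h\Vol$. Every $(n+1)$-dimensional space meets $Z'$ nontrivially. So there are $v_\e\in Z'$ with $\int v_\e^2d\mu_\e=1$ and $\int|\nabla v_\e|^2\le\la+o(\e)$. They are bounded in $H^1$, and
\[
0\le Q(v_\e)\le\la\e\Bigl(\int v_\e^2h-\int v_\e^2\,d\mu\Bigr)+o(\e).
\]
Hence $Q(v_\e)\to0$, $\int v_\e^2d\mu\to1$ and $\liminf\int v_\e^2h\ge1$. Let $\varphi\in Z'$ be a weak limit point. The Cauchy--Schwarz inequality for $Q$ on $Z$ gives $\varphi\in E$. The two inequalities follow from weak lower semicontinuity and Rellich's theorem.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_char}]
\emph{Step 1: the harmonic map.} We give $E$ the scalar product of $L^2(\mu)$. For $h$ as above, the form $\int\varphi\psi h$ defines a compact operator $K_h\ge0$ on $E$, and $\norm{K_h}\ge1$ by Proposition \ref{prop_var}. The operators $B\ge0$ on $E$ with $\tr B\le1$ form a weakly$^*$ compact convex set. By the minimax theorem, one of them satisfies $\tr(BK_h)\ge1$ for all $h$.

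Write $B=\sum\gamma_i\varphi_i\otimes\varphi_i$ with $\varphi_i$ orthonormal and $\gamma_i>0$, and let $\Phi:=(\sqrt{\gamma_i}\varphi_i)_i\in H^1(M;\ell^2)$. Then $R:=|\Phi|\ge1$ a.e., and hence $\mu$-a.e. Since $\int R^2d\mu\le1$, we have $R=1$ $\mu$-a.e. Let $u=\Phi/R$, the projection of $\Phi$ onto the unit ball. Then $\Phi-u$ vanishes $\mu$-a.e., so
\[
0=\int\nabla\Phi\cdot\nabla(\Phi-u)=\int|\nabla R|^2+R(R-1)|\nabla u|^2 .
\]
Thus $R\equiv1$. Testing the eigenvalue equation with $\psi\Phi$, $\psi\in C^\infty(M)$, gives \eqref{eq_rep}. So $\Phi$ is harmonic, and it is locally stable by Proposition \ref{prop_nbhd}.

\emph{Step 2: $\dim E<\infty$.} The elements of $E$ solve $\Delta\varphi+V\varphi=0$, and $V$ is smooth on the connected open set $M\setminus\Sigma$. We may assume $\Sigma\ne\emptyset$. By Proposition \ref{prop_nbhd}, $\Sigma$ has a stable neighbourhood $U$, and $U\neq M$ because $Q(1)<0$. By \cite[Theorem 1]{FS} there is a positive solution $\omega$ of $\Delta\omega+V\omega=0$ on $U\setminus\Sigma$. We have $Q(v)=\int\omega^2|\nabla(v/\omega)|^2$ on $C_c^\infty(U\setminus\Sigma)$, and this space is dense in $H^1_0(U)$.

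Let $\eta\in C_c^\infty(U)$ equal $1$ on an open set $U'\supset\Sigma$, and let $K=M\setminus U'$. For $\varphi\in E$, Fatou's lemma gives
\[
\int_{U\setminus\Sigma}\omega^2|\nabla(\eta\varphi/\omega)|^2\le Q(\eta\varphi)=\int\varphi^2|\nabla\eta|^2\le C_\eta\int_K\varphi^2 .
\]
Each component of $U\setminus\Sigma$ has a boundary point outside $U$, so it contains an open set where $\eta=0$. The Poincar\'e inequality then gives $\norm\varphi_{L^2(K')}\le C_{K'}\norm\varphi_{L^2(K)}$ for every compact $K'\subset M\setminus\Sigma$. Therefore $\norm\cdot_{L^2(K)}$ is a norm on $E$, and its unit ball is precompact by interior estimates. So $\dim E<\infty$, and $\Phi$ has $m<\infty$ components. As $\Phi$ is not constant, $m\ge2$.

\emph{Step 3: the index.} Suppose $\dim E_-<n$. Fix $x_0\notin\Sigma$ and extend $\varphi\mapsto\varphi(x_0)$ from $E$ to a bounded functional $l$ on $H^1$. We apply Proposition \ref{prop_var} with $Z'=Z\cap\ker l$ and with $h$ supported close to $x_0$. This contradicts the equicontinuity of the unit ball of $E$ at $x_0$. Hence (i) holds.

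\emph{Step 4: the converse.} Let $\la=\int V$ and $\mu=\la^{-1}V\Vol$. Then $\la_n(\mu)\ge\la$ by \eqref{eq_ind}, and $Q_V$ has a negative space $E_-$ of dimension $n$. Since $|\Phi|=1$ $\nu$-a.e., some nonzero component $\varphi$ of $\Phi$ satisfies $\int\varphi^2d\nu\ge\int\varphi^2d\mu$. Let $\mu_\e=\mu+\e(\nu-\mu)$. For $w\in E_-$, $t\in\R$ and small $\e\ge0$,
\[
Q_{\la\mu_\e}(w+t\varphi)\le-c\norm w^2+C\e\bigl(\norm w^2+|t|\norm w\bigr)\le C\e^2t^2,
\]
with constants depending on $\Phi$ and $\nu$. The space $E_-\oplus\R\varphi$ injects into $L^2(\mu)$. Approximating it by smooth functions gives $\la_n(\mu_\e)\le\la+C\e^2$. Thus $\la_n(\mu)=\la$ and \eqref{eq_sta} holds.
\end{proof}

\begin{remark}\label{rem_hp}
If $\la_n(\mu)=0$, then $\la_n(\mu+\e(\nu-\mu))=0$ for $\e<1$, so $\mu$ is stationary. This applies to any probability measure without atoms carried by a compact set of zero capacity. Next, points have zero capacity, so adding one atom to a measure without atoms raises the index by one. It follows that, if $\mu$ is as in Proposition \ref{prop_char}(i), then $\frac12(\mu+\delta_x)$ is stationary for $n+1$. In both cases absolute continuity fails.
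\end{remark}

\section{Regularity theory for stationary measures}\label{sec_reg}

In this section $d\ge3$, the numbers $\tau$ and $k$ are as in Theorem \ref{theor_main}, and $\Phi:M\to\Sp$ is a locally stable harmonic map. Constants depend only on $(M,g)$ and $\tau$. We write $D_r(z)$ for Euclidean balls, and
\[
P_s(x):=\Theta(x,16s)-\Theta(x,8s).
\]

\subsection{Blow-ups and cones}

\begin{proposition}\label{prop_comp}
Let $\Phi_i:M\to\Sp$ be locally stable harmonic maps, let $s_i\to0$, and let $\Psi_i(z):=\Phi_i(\exp_{x_i}(s_iz))$. Let $\Omega\subset\R^d$ be open, and suppose that each open $\Omega'\Subset\Omega$ is $\tau$-stable for $\Psi_i$, in the rescaled metric, when $i$ is large. Then, up to a subsequence and to linear isometries of $\ell^2$, the maps $\Psi_i$ converge in $H^1_{\rm loc}(\Omega;\ell^2)$ to a harmonic map $\Psi$ for which $\Omega$ is $\tau$-stable.
\end{proposition}

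\begin{proof}
Stability bounds the energy on compact subsets of $\Omega$. Cover $\Omega$ by countably many balls compactly contained in it, and list all their Neumann eigenfunctions as $\chi_1,\chi_2,\dots$ By the Gram--Schmidt process we can compose $\Psi_i$ with an isometry so that each vector $\int\Psi_i\chi_m$ lies in a finite-dimensional space that depends on $m$ only. On each ball, the tails of the Neumann expansions are small in $L^2$, uniformly in $i$.

So a subsequence converges, in $L^2_{\rm loc}$ and weakly in $H^1_{\rm loc}$, to a map $\Psi$ into $\Sp$. The right-hand side of \eqref{eq_cacc} with $w=\Psi_i-\Psi$ tends to zero. Hence the convergence is strong, and the equation and the stability inequality pass to the limit.
\end{proof}

The densities $\Theta$ converge on balls compactly contained in $\Omega$. By Proposition \ref{prop_eps} this has two consequences.
\begin{itemize}
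\item If $\Psi$ is smooth near a compact set, then on that set the $\Psi_i$ are eventually smooth, with uniformly bounded gradients.
\item If $\rho_i/s_i\to0$, every limit in $\Omega$ of rescaled points of $S_{\rho_i}(\Phi_i)$ is singular for $\Psi$.
\end{itemize}

We call \emph{cone} a nonconstant $0$-homogeneous harmonic map for which $\R^d$ is $\tau$-stable. The same compactness and the monotonicity formula show that $\Psi$ has a cone as a tangent map at each singular point $z$. This cone inherits the translation invariances of $\Psi$ near $z$. If $z\ne0$ and $\Psi$ is $0$-homogeneous near $z$, the cone is also invariant along $z$.

The next proof adapts the Bochner argument of Schoen and Uhlenbeck \cite{SU}.

\begin{proposition}\label{prop_cone}
\leavevmode
\begin{enumerate}[(i)]
\item Let $m\ge3$. If $\R^m\setminus\{0\}$ is $\tau$-stable for a nonconstant smooth $0$-homogeneous harmonic map, then $m\ge k$.
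\item If a cone is invariant along a subspace $L$, then $\dim L\le d-k$. If equality holds, the cone is smooth outside $L$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Let $u$ be the restriction of the map to $\Sp^p$, where $p=m-1$. Let $e=|\nabla u|^2$ and $\alpha=p/(p-1)$. Bochner's formula reads $\frac12\Delta e=|\nabla^2u|^2-e^2+(p-1)e$. The component of $\nabla^2u$ along $u$ has trace $-e$, so its squared norm is at least $e^2/p$. The remaining component $T$ satisfies $|\nabla e|^2\le4e|T|^2$. Hence, for $\e>0$,
\[
\frac12\Delta e\ge\frac{|\nabla e|^2}{4(e+\e)}+\frac1\alpha e(p-e).
\]
We multiply by $(e+\e)^{\alpha-1}$, integrate, and let $\e\to0$. For $\psi=e^{\alpha/2}$ this gives
\[
\int_{\Sp^p}(e-p)\psi^2\ge\frac{2\alpha-1}\alpha\int_{\Sp^p}|\nabla\psi|^2\ge\int_{\Sp^p}|\nabla\psi|^2 .
\]
Now we test stability with $\xi(|z|)\psi(z/|z|)$, where $\xi$ is almost optimal in Hardy's inequality. Since $\tau\ge1$, we obtain
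\[
\int_{\Sp^p}|\nabla\psi|^2+\frac{(m-2)^2}4\int_{\Sp^p}\psi^2\ge\tau\int_{\Sp^p}e\psi^2\ge\int_{\Sp^p}|\nabla\psi|^2+\tau p\int_{\Sp^p}\psi^2 .
\]
So $\tau_m\ge\tau$, that is, $m\ge k$.

(ii) A singular point outside $L$ produces a cone with a larger invariance space. So a cone with $\dim L$ maximal comes from a map on $\R^m$, $m=d-\dim L$, that is smooth away from the origin. Finiteness of the energy forces $m\ge3$. Test functions that vary slowly along $L$ show that $\R^m$ is $\tau$-stable for this map. Thus $m\ge k$ by (i), and both claims follow.
\end{proof}

\subsection{Stable balls}
We use the discrete Reifenberg theorem of \cite{NV}, in the form given by Mi\'skiewicz \cite[Theorem 1.1]{M}. For a measure $\sigma$ on $\R^d$ and an integer $1\le j<d$, let
\[
\beta(y,s)^2:=\inf_Ls^{-j-2}\int_{D_s(y)}\dist(\cdot,L)^2\,d\sigma ,
\]
where $L$ runs over the affine $j$-planes.

\begin{theorem}[\cite{NV,M}]\label{theor_reif}
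Let $D_{t_x}(x)\subset D_2(0)$ be disjoint balls, and let $\sigma=\sum t_x^j\delta_x$. Suppose that
$\int_{D_r(z)}\int_0^r\beta(y,s)^2\frac{ds}s\,d\sigma(y)\le Jr^j$
for every ball $D_r(z)\subset D_2(0)$. Then $\sigma(D_1(0))\le C(d)\max\{1,J^{1/2}\}$.
\end{theorem}

\begin{proposition}\label{prop_ball}
Let $k\le d$ and $R\le r_1$, and let $B_{4R}(a)$ be $\tau$-stable. Then
\[
\Vol(S_\rho\cap B_R(a))\le C\rho^kR^{d-k}\qquad\text{for all }\rho\le r_0 .
\]
\end{proposition}

\begin{proof}
Let $j=d-k$ and $S=S_\rho\cap B_R(a)$. We use normal coordinates at $a$. After a blow-up they differ from normal coordinates at the base point by a linear isomorphism. By stability, $\Theta(\cdot,R)\le C$ on $B_R(a)$.

\emph{Step 1: approximation by planes.} There is $\eta_1\in(0,1/16)$ such that, for $y\in S$ and $\rho/\eta_1\le s\le\eta_1R$, the quadratic form
\[
q(\xi):=s^{2-d}\int_{D_s(y)}|\partial_\xi\Phi|^2,\qquad\xi\in\R^d,
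\]
has at most $j$ eigenvalues below $\eta_1$. Otherwise Proposition \ref{prop_comp} gives a $\tau$-stable limit that is singular at $0$ and invariant near $0$ in $j+1$ directions. Its tangent cone contradicts Proposition \ref{prop_cone}(ii).

Since $X_x(z)=z-x+O(|z-x|^2)$, integrating \eqref{eq_mono} over $(8s,16s)$ gives
\[
s^{-d}\int_{D_{2s}(x)}|\partial_{z-x}\Phi(z)|^2\,dz\le CP_s(x).
\]
Here the error $Cs^2\Theta(x,8s)$ is absorbed by the first term on the right of \eqref{eq_mono}. Let $L$ be spanned by the $j$ lowest eigenvectors of $q$. Writing $x-x'=(z-x')-(z-x)$, we obtain for all $x,x'\in D_s(y)$
\begin{equation}\label{eq_plane}
\dist(x-x',L)^2\le\eta_1^{-1}q(x-x')\le Cs^2\bigl(P_s(x)+P_s(x')\bigr).
\end{equation}

\emph{Step 2: packing.} There are $\delta,C_0>0$ with the following property. Let $D_{t_x}(x)$ be finitely many disjoint balls with centres in $S\cap D_t(z_0)$, such that
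\[
\rho/\delta\le t_x\le t\le\delta R,\qquad\Theta(x,t/\delta)-\Theta(x,t_x)\le\delta .
\]
Then $\sum t_x^j\le C_0t^j$.

We take $\delta\le\eta_1/64$. If $j=0$ and $x\ne x'$ are centres, then \eqref{eq_plane} with $y=x$ and $s=2|x-x'|$ gives $1\le C\delta$. So for small $\delta$ there is at most one ball.

Let $j\ge1$. Set $\sigma=\sum t_x^j\delta_x$, $\sigma_s=\sum_{t_x\le s}t_x^j\delta_x$ and $\Gamma=\sup_{z,s}s^{-j}\sigma_s(D_s(z))<\infty$. Let $y$ be a centre and $s\le2t$. If $D_s(y)$ contains no other centre, then $\beta(y,s)=0$. Otherwise all centres in $D_s(y)$ have $t_x\le s$. Using \eqref{eq_plane} with $x'$ a centre in $D_s(y)$ at which $P_s$ is least, we get
$\beta(y,s)^2\le Cs^{-j}\int_{D_s(y)}P_s\,d\sigma_s$. For $r\le2t$, Fubini's theorem then gives
\[
\int_{D_r(z)}\int_0^r\beta(y,s)^2\frac{ds}s\,d\sigma(y)\le C\Gamma\int_{D_{2r}(z)}\int_{t_x}^rP_s(x)\frac{ds}s\,d\sigma_r(x)\le C\delta\Gamma^2r^j .
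\]
For $s\le t$ we apply Theorem \ref{theor_reif}, rescaled, to the balls with centre in $D_s(z)$ and radius at most $s$. Radii $s>t$ do not increase the supremum defining $\Gamma$. Hence $\Gamma\le C\max\{1,\sqrt\delta\,\Gamma\}$, and so $\Gamma\le C$ for small $\delta$.

\emph{Step 3: a dichotomy.} Fix $\gamma\in(0,1/8]$. The following holds for all sufficiently small $\eta>0$. Let $\rho/\eta\le r\le\eta R$, let $Y\subset S$ have diameter at most $4r$, and suppose that $\Theta(\cdot,r/\eta)\le b$ on $Y$. Then one of the following occurs:
\begin{enumerate}[(a)]
\item $\Theta(\cdot,\gamma r/8)\ge b-\delta$ on $Y$;
\item the set $F=\{x\in Y:\Theta(x,\eta r)>b-\eta\}$ lies within $\gamma r$ of an affine $(j-1)$-plane. For $j=0$ this means $F=\emptyset$.
\end{enumerate}

Suppose that both fail along a sequence with $\eta\to0$. Then $b$ stays bounded, and we may assume that it converges. The set $F$ contains $j+1$ points, each at distance at least $\gamma r$ from the affine hull of the previous ones. We blow up at scale $r$ at the first of them. The limit $\Psi$ has $\Theta(z_l,\cdot)\equiv b$ at $j+1$ affinely independent points $z_l$, so it is homogeneous about each of them.

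Thus $\Psi$ is a cone invariant along their span $L$, and $\Theta(z,\cdot)\equiv b$ for $z\in L$. By Proposition \ref{prop_cone}(ii), $\Psi$ is smooth outside $L$. But the points violating (a) subconverge to a singular point $z$ with $\Theta(z,\gamma/8)\le b-\delta$. This is a contradiction.

\emph{Step 4: a tree.} Let $Y_0$ be a maximal $\rho$-separated subset of $S$. For $i\ge1$, let $Y_i$ be a maximal $\rho\gamma^{-i}$-separated subset of $Y_{i-1}$. A \emph{node} is a pair $v=(x,i)$ with $x\in Y_i$; it has centre $x$ and radius $r_v=\rho\gamma^{-i}$. Its parent is $(x',i+1)$, where $x'$ is a chosen point of $Y_{i+1}$ nearest to $x$. We count a node among its own descendants. Let $Y_v\subset Y_0$ be the set of centres of the descendants of $v$. Then $Y_v\subset D_{2r_v}(x)$, and $v$ has at most $C\gamma^{-d}$ children.

Suppose that neither of $v=(x,i)$ and $w=(y,i')$ descends from the other. We claim that $D_{r_v/8}(x)$ and $D_{r_w/8}(y)$ are disjoint. This is clear if $i=i'$. If $i'<i$, let $(y',i-1)$ be the ancestor of $w$ at level $i-1$. Its parent is not $v$, so $|y'-x|\ge r_v/2$. Hence $|y-x|\ge r_v/2-2\gamma r_v\ge r_v/4$, which proves the claim.

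We take $\eta\le\gamma\delta/8$ as in Step 3. We say that $v$ has \emph{height at most $b$} if $r_v\le\eta R$ and $\Theta(\cdot,r_v/\eta)\le b$ on $Y_v$. This property passes to descendants. Fix such a node $v$. A descendant $w$ is \emph{terminal} if $\eta r_w<\rho$, or if $\Theta(\cdot,\eta r_w)\le b-\eta$ on $Y_w$. Otherwise Step 3 applies to $Y_w$ with $r=r_w$. We then call $w$ \emph{good} if (a) holds, and \emph{bad} if not.

If $w'$ is a non-terminal child of a bad node $w$, then $Y_{w'}$ meets the set $F$ of $w$. So the centre of $w'$ is within $3\gamma r_w$ of the plane in (b). Hence a bad node has at most $C_1\gamma^{1-j}$ non-terminal children, where $C_1=C_1(d)$.

Every branch ends at level $0$ in a terminal node. Let $m(w)$ be the sum of $r_u^j$ over the first terminal nodes $u$ on the branches starting at $w$. Let $T$ be the maximum of $m(w)/r_w^j$ over the descendants $w$ of $v$. Starting at such a $w$, follow each branch until it first reaches a node that is not good. The family $\mathcal F$ so obtained is either $\{w\}$, or consists of pairwise incomparable children of good nodes. In the second case Step 2 applies, with radii $r_u/8$ and $t=2r_w$. In both cases $\sum_{u\in\mathcal F}r_u^j\le C_2r_w^j$, with $C_2$ independent of $\gamma$ and $\eta$.

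Each $u\in\mathcal F$ is terminal or bad, so $m(u)\le(C\gamma^{-d}+C_1\gamma T)r_u^j$. Therefore
\[
T\le C_2\bigl(C\gamma^{-d}+C_1\gamma T\bigr).
\]
We now fix $\gamma$ with $C_1C_2\gamma\le1/2$, and then $\eta$. It follows that $m(v)\le Cr_v^j$.

\emph{Step 5: induction on the height.} We claim that $\#Y_v\le C(b)(r_v/\rho)^j$ whenever $v$ has height at most $b$. For $b<0$ there is no such node. Assume the claim for $b-\eta$, and let $u$ be a terminal descendant of $v$. If $\eta^2r_u<\rho$, then $\#Y_u\le C$. Otherwise, the descendants of $u$ at the highest level with radius at most $\eta^2r_u$ are boundedly many, and they have height at most $b-\eta$. In both cases $\#Y_u\le C'(b)(r_u/\rho)^j$. The claim follows from $m(v)\le Cr_v^j$.

If $\rho>\eta R$, the proposition is trivial. Otherwise, the nodes at the highest level with radius at most $\eta R$ are boundedly many and have bounded height. So $\#Y_0\le C(R/\rho)^j$, and $\Vol(S)\le C\rho^d\,\#Y_0\le C\rho^kR^{d-k}$.
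\end{proof}

\subsection{Stable annuli}

\begin{proposition}\label{prop_neck}
Let $k\ge d$. There is $\eta\in(0,1/16)$ with the following property. Suppose that $s\le\eta r_0$, that $B_{s/\eta}(a)\setminus\overline B_{\eta s}(a)$ is $\tau$-stable, and that $P_s(a)\le\eta$. Then $\Phi$ is smooth and $|\nabla\Phi|\le1/(\eta s)$ on $B_{4s}(a)\setminus B_{s/2}(a)$. If $k>d$, the same holds on all of $B_{4s}(a)$.
\end{proposition}

\begin{proof}
Consider a sequence of counterexamples with $\eta\to0$, and blow up at $a$ at scale $s$. The limit $\Psi$ is $\tau$-stable on $\R^d\setminus\{0\}$, and by \eqref{eq_mono} it is homogeneous on $D_8\setminus\{0\}$. A singular point in this set would give a cone invariant along a line, against Proposition \ref{prop_cone}(ii). So $\Psi$ is smooth there, and the first assertion holds along the sequence.

If $k>d$, Proposition \ref{prop_cone}(i), applied to the homogeneous extension, shows that $\Psi$ is constant on $D_8\setminus\{0\}$. Then $\Theta(a,4s)\to0$ by \eqref{eq_shell}, and Proposition \ref{prop_eps} gives the bound on $B_s(a)$ as well.
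\end{proof}

For $0\le r<R$ and an annulus $A=B_R(a)\setminus B_r(a)$, we set $A^*:=\{r/2<\dist(a,\cdot)<2R\}$. Note that
\begin{equation}\label{eq_inner}
B_{t/2}(y)\subset A^*\qquad\text{whenever }t:=\dist(a,y)\in[r,R].
\end{equation}
The constants in the next statement do not depend on $R/r$.

\begin{proposition}\label{prop_ann}
Let $R\le r_1$ and let $A^*$ be $\tau$-stable. Then:
\begin{enumerate}[(i)]
\item $\int_AV\le CR^{d-2}$;
\item if $k\le d$, then $\Vol(A\cap S_\rho)\le C\rho^kR^{d-k}$ for all $\rho\le r_0$;
\item if $k>d$, then $\Phi$ is smooth and $|\nabla\Phi|\le C/R$ on $A$. Moreover, there is a constant $K>1$ such that the same holds on $B_{R/K}(a)$ whenever $r\le R/K$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (i), we test stability with a cutoff function that equals $1$ on $A$ and has energy at most $C(r^{d-2}+R^{d-2})$. The case $r=0$ follows by a limit.

We split $A\setminus\{a\}$ into the shells $T_s=A\cap B_{2s}(a)\setminus B_s(a)$, where $s=2^{-i}R$, $i\ge1$ and $2s>r$. Each shell is covered by boundedly many balls of radius $s/8$ centred in it. If $k\le d$, then \eqref{eq_inner} and Proposition \ref{prop_ball} give
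\begin{equation}\label{eq_Ts}
\Vol(T_s\cap S_\rho)\le C\rho^ks^{d-k}.
\end{equation}
For $k<d$, summing over $s$ proves (ii).

Let $k\ge d$. We call $s$ a \emph{neck scale} if it satisfies the assumptions of Proposition \ref{prop_neck}. We claim that all but a bounded number of the scales are neck scales. Indeed, all but a bounded number satisfy $r/\eta\le s\le\eta R$, and for these the stability assumption holds. If there is such a scale, then $r\le R/4$, so $\Theta(a,R)\le C$ by \eqref{eq_shell} and (i). The sum of $P_s(a)$ over these scales telescopes, and it is at most $\Theta(a,R)$. This proves the claim.

Let $k=d$. At a neck scale we have $\Theta(y,\rho)\le C\rho^2/s^2$ for $y\in T_s$ and $\rho\le s/2$. So $T_s\cap S_\rho=\emptyset$ unless $s\le C\rho$. All neck scales together therefore contribute at most $C\rho^d$ to the volume. For the remaining scales we use \eqref{eq_Ts}, and (ii) follows.

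Let $k>d$. If $K$ is large and $r\le R/K$, there is a neck scale $s\ge R/K$. Proposition \ref{prop_neck} then gives the last assertion of (iii). Applying this assertion inside the balls in \eqref{eq_inner}, we see that $\Phi$ is smooth near each $y\in A\setminus\{a\}$, with $|\nabla\Phi|(y)\le C/\dist(a,y)$. This bounds the gradient on $A\setminus B_{R/K}(a)$. Finally, $A$ meets $B_{R/K}(a)$ only if $r<R/K$, and then the last assertion applies there.
\end{proof}

\subsection{Estimates in terms of the index}
We recall \cite[Theorem 1.1]{GNY} in the case of a closed manifold.

\begin{theorem}[\cite{GNY}]\label{theor_GNY}
There is $c=c(M,g)>0$ such that, for every finite measure $\sigma\ge0$ on $M$ without atoms and every integer $m\ge1$, there are annuli $A_1,\dots,A_m$ with $\sigma(A_i)\ge c\,\sigma(M)/m$ and with $A_1^*,\dots,A_m^*$ pairwise disjoint.
\end{theorem}

\begin{proposition}\label{prop_loc}
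Let $x\in M$ and $r\le r_1$, and suppose that $J:=1+\ind(\tau V;B_{2r}(x))$ is finite. Then:
\begin{enumerate}[(i)]
\item $\int_{B_r(x)}V\le Cr^{d-2}J^{2/d}$;
\item if $k\le d$, then $\Vol(B_r(x)\cap S_\rho)\le C\rho^kr^{d-k}J^{k/d}$ for all $\rho\le r_0$;
\item if $k>d$, then $\Phi$ is smooth, $\int_{B_r(x)}V^{d/2}\le CJ$ and $V(x)\le e^{CJ}r^{-2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\sigma\ne0$ be a finite measure without atoms, concentrated on $B_r(x)$. We claim that there is an annulus $A$, of outer radius $R\le rJ^{-1/d}$, such that $A^*$ is $\tau$-stable and
\begin{equation}\label{eq_select}
\sigma(M)\le CJ\,\sigma(A).
\end{equation}

We apply Theorem \ref{theor_GNY} with $m=pJ$, for an integer $p$ to be chosen. Let $a_i$ be the centre of $A_i$ and $R_i$ its outer radius, and pick $y_i\in A_i\cap B_r(x)$. The set $A_i^*\cap B_{2r}(x)$ contains a ball of radius $\frac12\min\{R_i,r/10\}$. Indeed, by \eqref{eq_inner}, we can centre it at $y_i$ if $\dist(a_i,y_i)\ge r/10$, and otherwise at a point at distance $\min\{R_i,r/10\}$ from $a_i$.

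Comparing volumes, at most $CJ$ of the annuli have $R_i>rJ^{-1/d}/10$. For the others $A_i^*\subset B_{2r}(x)$, so fewer than $J$ of these sets fail to be $\tau$-stable. The claim follows with $p>C+1$.

We now use \eqref{eq_select} and Proposition \ref{prop_ann}, with $\sigma$ the restriction to $B_r(x)$ of $V\Vol$ and of $\mathbf 1_{S_\rho}\Vol$. This gives (i) and (ii). If $k>d$, then $\Phi$ is smooth, because by Proposition \ref{prop_nbhd} and the argument below the gradient bound holds near every point at which $\tau V$ has locally finite index; we record the details for $B_{2r}(x)$, which is all that is used.

Let $y\in B_{2r}(x)$ and let $t\le r$ be such that $B_{2t}(y)\subset B_{2r}(x)$. For $0\le i<J$, consider the annuli centred at $y$ with outer radius $R_i=t(4K)^{-i}$ and inner radius $R_i/K$. Their enlargements are disjoint subsets of $B_{2r}(x)$, so one of them is $\tau$-stable. By Proposition \ref{prop_ann}(iii), $\Phi$ is smooth near $y$ and $|\nabla\Phi|(y)\le C(4K)^J/t$. So smoothness in (iii) holds on $B_{2r}(x)$, which is how that assertion is to be read, and $y=x$, $t=r$ gives the pointwise bound. Finally, \eqref{eq_select} for the restriction of $V^{d/2}\Vol$ to $B_r(x)$ gives the integral bound.
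\end{proof}

\begin{proof}[Proof of Theorem \ref{theor_main}]
We have $V=\la f$, and $\ind(\tau V)\le N$ by \eqref{eq_ind}. So Proposition \ref{prop_loc} applies on every ball of radius $r_1$, with $J\le2N$. Covering $M$ by finitely many such balls, we obtain (i). For $k\le d$ we obtain $\Vol(S_\rho)\le C\rho^kN^{k/d}$. If $16\rho\le r_0$, the set in \eqref{eq_main} is contained in $S_{16\rho}$ by Proposition \ref{prop_eps}. For larger $\rho$, \eqref{eq_main} is trivial.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The upper bounds in (i) and (ii) are the case $\tau=1$, $N=n$ of Theorem \ref{theor_main}. The lower bound in (i) is the Cwikel--Lieb--Rozenblum inequality on $M$ (see \cite{LS}, applied to $1-\Delta$):
\begin{equation}\label{eq_CLR}
\ind(V)\le C\Bigl(1+\int_MV^{d/2}\Bigr).
\end{equation}
For (iii), smoothness implies \eqref{hp_compact}, which implies $\la_\infty(\mu)=\infty$. If $\la_\infty(\mu)>\tau_d\la_n(\mu)$, choose $N\ge n$ with $\tau:=\la_N(\mu)/\la_n(\mu)>\tau_d$. Then $k>d$, and Theorem \ref{theor_main}(i) applies.
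\end{proof}

\section{Uniform estimates for maximizers}\label{sec_max}

In this section $d\ge3$ and $\tau=1$. We set
\[
\mathcal V_m:=\sup\Bigl\{\int_MW:\ W\in L^\infty(M),\ \ind(W)\le m\Bigr\},
\]
where $W$ may change sign. Thus $\mathcal V_0=0$. By \cite[Section 1.3.5]{KS2}, which builds on \cite{GNS}, the supremum does not change if $W$ is required to be smooth and nonnegative. In particular $\mathcal V_m\le\Lambda_m$.

We glue potentials by the localization identity
\begin{equation}\label{eq_glue}
Q_W(v)=Q_{W_1}(v\sin\vartheta)+Q_{W_2}(v\cos\vartheta),\qquad W:=W_1\sin^2\vartheta+W_2\cos^2\vartheta-|\nabla\vartheta|^2,
\end{equation}
valid for every smooth function $\vartheta$. Let $V_n=\Lambda_nf_n$ and $s_n=r_1n^{-1/d}$. The measure $\mu_n$ is stationary and satisfies \eqref{hp}, so $\ind(V_n)=n$. Weyl's law for $\Vol$ and Proposition \ref{prop_loc}(i) give
\begin{equation}\label{eq_order}
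cs_n^{-2}\le\Lambda_n\le Cs_n^{-2}.
\end{equation}
We first show that the index of a maximizer cannot concentrate.

\begin{proposition}\label{prop_spread}
For all $x\in M$ and $s_n\le r\le2r_1$, we have $\ind(V_n;B_r(x))\le C(r/s_n)^d$.
\end{proposition}

\begin{proof}
Write $s=s_n$. We claim that there is an integer $J_0=J_0(M,g)\ge1$ with
\begin{equation}\label{eq_incr}
\mathcal V_{m+J_0}\ge\mathcal V_m+s^{d-2}\qquad\text{for }0\le m\le n .
\end{equation}
Let $W_1\ge0$ be smooth with $\ind(W_1)\le m$. By \eqref{eq_order} and averaging, there is a ball $B_s(y)$ with $\int_{B_s(y)}W_1\le Cs^{d-2}$. Let $\vartheta=0$ on $B_{s/2}(y)$ and $\vartheta=\pi/2$ outside $B_{3s/4}(y)$, with $|\nabla\vartheta|\le C/s$. Let $W_2=bs^{-2}$ for a constant $b$. Then
\[
\int_MW\ge\int_MW_1+(cb-C)s^{d-2},\qquad\ind(W)\le m+\ind(bs^{-2};B_s(y)).
\]
We fix $b$ with $cb-C\ge1$. By scaling, the last index is bounded independently of $s$ and $y$. This proves \eqref{eq_incr}.

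Now let $\iota(r)=\ind(V_n;B_r(x))$ and $s\le r\le r_1/2$. Let $\vartheta=0$ near $\overline B_r(x)$ and $\vartheta=\pi/2$ outside $B_{2r}(x)$, with $|\nabla\vartheta|\le C/r$. We use \eqref{eq_glue} with $W_1=\min\{V_n,T\}$ and $W_2=0$. Then $\ind(W)\le\ind(V_n;M\setminus\overline B_r(x))\le n-\iota(r)$. Letting $T\to\infty$ and using \eqref{eq_incr}, we get
\[
\Lambda_n-\int_{B_{2r}(x)}V_n-Cr^{d-2}\le\mathcal V_{n-\iota(r)}\le\Lambda_n-\lfloor\iota(r)/J_0\rfloor s^{d-2}.
\]
By Proposition \ref{prop_loc}(i) it follows that $1+\iota(r)\le C(r/s)^{d-2}(1+\iota(4r))^{2/d}$.

Hence $a(r):=(s/r)^d(1+\iota(r))$ satisfies $a(r)\le Ca(4r)^{2/d}$ for $s\le r\le r_1/2$. For $r_1/2<r\le2r_1$ we have $a(r)\le C$, since $\iota(r)\le n$. As $2/d<1$, iteration shows that $a\le C$ on $[s,2r_1]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theor_max}]
If $d\le6$, Propositions \ref{prop_spread} and \ref{prop_loc}(iii) with $r=s_n$ give $V_n\le Cs_n^{-2}$. So $f_n\le C$ by \eqref{eq_order}. For $d\ge7$, (i) follows from Corollary \ref{cor}(ii) and \eqref{eq_order}. Propositions \ref{prop_spread} and \ref{prop_loc}(i) give $\int_{B_r(x)}V_n\le Cr^ds_n^{-2}$ for $s_n\le r\le r_1$. This proves (ii), which is trivial for $r\ge r_1$.

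For (iii) we use Dirichlet--Neumann bracketing, in the spirit of the subadditivity argument of \cite{CE}. Let $\kappa_d$ be the supremum of $m^{-2/d}\int W$ over all integers $m\ge1$ and all $W\in L^\infty((0,1)^d)$ for which $Q_W$ has index at most $m$ on $H^1((0,1)^d)$. The choice $W=\pi^2$, $m=1$ shows that $\kappa_d>0$.

Given a small $\e>0$, we choose countably many disjoint open sets $U_i$ of diameter less than $\e$. We require that they cover $M$ up to a null set, and that each is $(1+\e)$-bi-Lipschitz to a Euclidean cube. We transport potentials through these maps as measures, and multiply them by $1-C\e$. In either direction, this does not increase the index on $H^1$.

\emph{Lower bound.} Let $(m,W)$ be as in the definition of $\kappa_d$, with $\int W>0$. Let $t^d=(1+\e)^dm\Vol(M)/n$. For large $n$, the cubes corresponding to the $U_i$ contain a family of disjoint cubes of side $t$ whose number lies between $(1-C\e)n/m$ and $n/m$. We put a translate of $t^{-2}W(\cdot/t)$ on each of them, transport it to $M$, and extend by zero. The resulting potential has index at most $n$, and its integral is at least $(1-C\e)\frac nmt^{d-2}\int W$. Therefore
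\begin{equation}\label{eq_lower}
\liminf_{n\to\infty}n^{-2/d}\Lambda_n\ge\kappa_d\Vol(M)^{1-2/d}.
\end{equation}
In particular $\kappa_d<\infty$, by \eqref{eq_order}.

\emph{Upper bound.} Let $\mathfrak m=\Vol/\Vol(M)$. Consider any subsequence along which $\mu_n\rightharpoonup\mu_\infty$ and $n^{-2/d}\Lambda_n\to L\kappa_d\Vol(M)^{1-2/d}$. Then $L\ge1$ by \eqref{eq_lower}, and $\mu_\infty=f_\infty\mathfrak m$ with $f_\infty$ bounded, by (ii). Let $n_i=\ind(V_n;U_i)$. Passing to a further subsequence, $n_i/n\to\theta_i$ for all $i$, and $\sum\theta_i\le1$.

Let $\vartheta\in C_c^\infty(U_i)$. By \eqref{eq_glue}, the potential $\min\{V_n,T\}\sin^2\vartheta-|\nabla\vartheta|^2$ has index at most $n_i$ on $H^1(U_i)$. We transport it to a cube, rescale, and let $T\to\infty$. This gives
\[
\Lambda_n\int\sin^2\vartheta\,d\mu_n\le(1+C\e)\kappa_d\,n_i^{2/d}\Vol(U_i)^{1-2/d}+\int|\nabla\vartheta|^2 .
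\]
For $n_i=0$ the same inequality follows by testing with a constant. We divide by $n^{2/d}$, let $n\to\infty$, and then let $\sin^2\vartheta$ increase to $\mathbf 1_{U_i}$. We obtain
\[
L\mu_\infty(U_i)\le(1+C\e)\,\theta_i^{2/d}\,\mathfrak m(U_i)^{1-2/d}.
\]
So $f^\e:=\sum_i\frac{\mu_\infty(U_i)}{\mathfrak m(U_i)}\mathbf 1_{U_i}$ satisfies $L\norm{f^\e}_{L^{d/2}(\mathfrak m)}\le1+C\e$. As $\e\to0$, $f^\e$ converges weakly to $f_\infty$. Hence
\[
L\norm{f_\infty}_{L^{d/2}(\mathfrak m)}\le1=\norm{f_\infty}_{L^1(\mathfrak m)} .
\]
Since $d/2>1$, Jensen's inequality forces $L=1$ and $f_\infty\equiv1$. This proves (iii).
\end{proof}

\section{Optimality of the estimates}\label{sec_ex}

\subsection{The thresholds $\tau_k$}
Let $7\le k\le d$. On $\Sp^d\subset\R^k\times\R^{d+1-k}$ consider the equator map $\Phi(x,y)=x/|x|$, studied in this context in \cite{V1}. With $s=|x|$ we have $V=(k-1)s^{-2}$. So $\Sigma=\{s=0\}$ has dimension $d-k$, and $\Vol\{V>\rho^{-2}\}$ is comparable to $\rho^k$ for small $\rho$. In particular $V\notin L^{k/2}$.

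We claim that $\ind(\tau_kV)<\infty$. Let $a=(k-2)/2$, so that $\tau_kV=a^2s^{-2}$. From
\[
\Delta s^p=p(p+k-2)s^{p-2}-p(p+d-1)s^p
\]
we see that $\omega=s^{-a}(2-s)$ satisfies $-\Delta\omega-a^2s^{-2}\omega\ge(\frac1{2s}-C)\omega$. Hence
\[
Q_{\tau_kV}(v)\ge\int\omega^2|\nabla(v/\omega)|^2+\Bigl(\frac1{2s}-C\Bigr)v^2\qquad\text{for }v\in C_c^\infty(\Sp^d\setminus\Sigma).
\]
The set of such $v$ with $Q_{\tau_kV}(v)\le0$ and $\norm v_{L^2}=1$ is therefore precompact in $L^2$. Since $\Sigma$ has zero capacity, the claim follows.

As $\tau_k>1$, the map $\Phi$ has finite spectral index $n\ge1$. By Proposition \ref{prop_char}(ii) its normalized energy measure $\mu$ is stationary, and $\la_N(\mu)\ge\tau_k\la_n(\mu)$ for large $N$. So the codimension and the integrability exponent in Theorem \ref{theor_main}(ii) are optimal for every $\tau$. The case $k=d$ shows that, for $d\ge7$, the strict inequality in Corollary \ref{cor}(iii) cannot be relaxed.

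\subsection{The powers of $N$}
On the round sphere $\Sp^d$, the squares of an orthonormal basis of any eigenspace add up to a constant. So the normalized volume is stationary for every $n$ with $\la_{n-1}<\la_n$. For this measure $\la f$ is a constant comparable to $n^{2/d}$, and by Weyl's law one can take $N\le C(d,\tau)n$. Thus the bounds for $\int(\la f)^{d/2}$ and $\norm{\la f}_{L^{k/2,\infty}}$ have the right order. We do not claim that the power of $N$ in the bound for $\mathcal H^{d-k}(\Sigma)$ is optimal.

\subsection{Exponential growth}
Let $3\le d\le6$. Bizo\'n and Chmaj \cite{BC} constructed smooth harmonic maps $\Sp^d\to\Sp^d$ of the form
\[
(\xi\sin\theta,\cos\theta)\mapsto(\xi\sin\alpha(\theta),\cos\alpha(\theta)),\qquad\xi\in\Sp^{d-1},
\]
for which $\cos\alpha$ changes sign arbitrarily many times. The function $\cos\alpha$ solves $\Delta v+Vv=0$, so the band formed by two adjacent nodal domains is not stable. Hence the spectral indices $n$ of these maps are unbounded.

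In the variable $t=\log\tan(\theta/2)$ the equation for $\alpha$ is
\[
\alpha''-(d-2)\tanh(t)\,\alpha'=(d-1)\sin\alpha\cos\alpha .
\]
The function $G=(\alpha')^2-(d-1)\sin^2\alpha$ tends to $0$ at $\pm\infty$, and $G'$ has the sign of $t$. So $G\le0$, which gives $V\le2(d-1)/\sin^2\theta$. It follows that $\int V^{d/2}\le C\log(2+\max V)$. By \eqref{eq_CLR}, $\max V\ge e^{cn}$ for large $n$.

By Proposition \ref{prop_char}(ii), these maps induce stationary measures. So the exponential bound in Theorem \ref{theor_main}(i) is attained, up to the constant, for $\tau=1$ and $N=n$. In particular, the uniform bound of Theorem \ref{theor_max}(i) does not extend from maximizers to stationary measures.

\end{document}
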